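\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Quest}[Thm]{Question}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\newenvironment{enuma}{\begin{enumerate}[\rm(a)]}{\end{enumerate}}
\newenvironment{enumi}{\begin{enumerate}[\rm(i)]}{\end{enumerate}}

\newcommand{\calf}{\mathcal{F}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
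\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Syl}{Syl}
\newcommand{\cHom}{\overline{\Hom}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\nsg}{\trianglelefteq}

\begin{document}

\title{Realizability of fusion systems by torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every saturated fusion system over a finite $p$-group is the
fusion system of a simple torsion group with respect to a Sylow $p$-subgroup.
The same holds over discrete $p$-toral groups, provided that one takes the
closure of the fusion system of the group. When $p=2$ there is a converse, so
that a fusion system is saturated if and only if a torsion group realizes it.

In particular, the Benson--Solomon systems and the fusion system of the
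$2$-compact group $DI(4)$, which locally finite groups cannot realize, all come
from simple torsion groups. It also follows that the Brauer--Suzuki theorem and
Glauberman's $Z^*$-theorem are false for torsion groups.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a prime $p$. When $S$ is a $p$-subgroup of a group $G$, the subgroups of $S$
and the homomorphisms between them given by conjugation in $G$ form a category
$\calf_S(G)$. Puig axiomatized the properties that this category has when $G$ is
finite and $S$ is a Sylow $p$-subgroup. A category satisfying his axioms is
called a \emph{saturated fusion system} over $S$, and it is \emph{exotic} if it
does not arise from a finite group in this way. The best known exotic examples
are the Benson--Solomon systems $\calf_{\rm Sol}(q)$ at the prime $2$ \cite{LO}.
The theory was extended in \cite{BLOa} to \emph{discrete $p$-toral groups}, the
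extensions of $(\Z/p^\infty)^r$ by finite $p$-groups, so as to include compact
Lie groups and $p$-compact groups.

One would like a class of groups whose fusion systems are precisely the
saturated ones. Throughout, a \emph{Sylow $p$-subgroup} of a possibly infinite
group is a $p$-subgroup that contains a conjugate of every $p$-subgroup. Two
kinds of infinite groups have been studied in this connection.

The first kind are groups acting on trees. Robinson \cite{Robinson} and Leary
and Stancu \cite{LS} realized each saturated fusion system over a finite
$p$-group by an amalgam or an iterated HNN extension. See \cite{AC} for
$\calf_{\rm Sol}(q)$, and \cite{GL} for discrete $p$-toral groups. This class is
too large, since the construction in \cite{LS} works just as well for fusion
systems that are not saturated.

The second kind are linear torsion groups and, more generally, locally finite
groups, which Broto, Levi, and Oliver studied in \cite{BLOc,BLOd}. Their fusion
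systems are saturated, but this class is too small. By \cite[Theorem A]{BLOc}, no
exotic system over a finite $p$-group is realized by a locally finite group.
Many systems over infinite groups are excluded as well, among them that of the
$2$-compact group $DI(4)$ (see \cite[\S8]{BLOc} and \cite{BLOd}).

We show here that at the prime $2$, the right class is that of \emph{all} torsion
groups.

\begin{Th}[Theorem \ref{t:finite}]\label{ThA}
The following are equivalent for a fusion system $\calf$ over a finite $2$-group
$S$.
\begin{enuma}
\item $\calf$ is saturated.
\item $\calf=\calf_S(G)$ for a torsion group $G$ in which $S$ is a maximal
$2$-subgroup.
\item $\calf=\calf_S(G)$ for a finitely generated torsion group $G$ with
$S\in\Syl_2(G)$.
\item $\calf=\calf_S(G)$ for an infinite simple torsion group $G$ with
$S\in\Syl_2(G)$.
\end{enuma}
\end{Th}

Thus each $\calf_{\rm Sol}(q)$ is the $2$-fusion system of a simple torsion
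group. The implication (b)$\Rightarrow$(a) is an elementary consequence of the
fact that two involutions generate a dihedral group. The substance of the theorem
lies in the other direction, which holds at every prime and over every discrete
$p$-toral group. To state it, let $\ov\calf_S(G)$ be the \emph{closure} of
$\calf_S(G)$, as defined in \cite{BLOd}. Its morphisms are the homomorphisms
between subgroups of $S$ that agree with a conjugation in $G$ on each finite
subgroup.

\begin{Th}[Theorem \ref{t:main}]\label{ThB}
Let $p$ be any prime, and let $\calf$ be a saturated fusion system over a
discrete $p$-toral group $S$. Then $S$ is a subgroup of a countably infinite
simple torsion group $G$ such that
\begin{enuma}
\item every finite $p$-subgroup of $G$ is conjugate to a subgroup of $S$;
\item every $p$-subgroup of $G$ is isomorphic to a subgroup of $S$; and
\item $\calf=\ov\calf_S(G)$.
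\end{enuma}
If $S$ is finite, then $S\in\Syl_p(G)$ and $\calf=\calf_S(G)$.
\end{Th}

In other words, if ``locally finite'' is replaced by ``torsion'' in the
definition of LF-realizability in \cite{BLOd}, then every saturated fusion system
becomes realizable. When $p=2$, nothing else does.

\begin{Th}[Theorems \ref{t:sat} and \ref{t:main}]\label{ThC}
A fusion system $\calf$ over a discrete $2$-toral group $S$ is saturated if and
only if $\calf=\ov\calf_S(G)$ for a torsion group $G\ge S$ each of whose finite
$2$-subgroups is conjugate to a subgroup of $S$.
\end{Th}

The restriction to $p=2$ in Theorems \ref{ThA} and \ref{ThC} is necessary (Example
\ref{ex:odd}). When $S$ is infinite, we do not know whether the closure can be
dispensed with in Theorem \ref{ThB}. We also make no claim about the homotopy
type of $BG^\wedge_p$.

Theorem \ref{ThB} has consequences for torsion groups even when $\calf$ is the
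fusion system of $S$ itself.

\begin{Co}[Corollary \ref{c:Z*}]\label{CoD}
Every finite $2$-group $S$ is a Sylow $2$-subgroup of an infinite simple torsion
group. If $S\ne1$ is cyclic or generalized quaternion, then in such a group the
product of any two involutions has odd order.
\end{Co}

Shunkov asked whether the theorems of Burnside and of Brauer and Suzuki on groups
with cyclic or quaternion Sylow $2$-subgroups extend to torsion groups. Borovik
asked the same about Glauberman's $Z^*$-theorem. These are Problems 4.75 and 11.13
in \cite{Kourovka}, and Corollary \ref{CoD} answers both in the negative.

The group in Theorem \ref{ThB} is a direct limit of hyperbolic groups. The idea
of producing torsion groups by killing, one at a time, high powers of elements in
a hyperbolic group is due to Gromov and Ol'shanskii \cite{Olsh}. We use it in the
form of the Dehn filling theorems of Osin \cite{Osin} and Sun \cite{Sun}, and we
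create conjugacies by HNN extensions as in \cite{LS}.

The difficulty is that a filling replaces a virtually cyclic subgroup $E$ by a
finite quotient $E/N$, which in general must contain new $p$-elements. This
happens when $E$ induces an outer automorphism of order $p$ on a finite
$p$-subgroup. It also happens when $p=2$ and $E$ is generated by two involutions
that have to stay nonconjugate. Our main observation is that saturation is exactly
what is needed to control these elements. It allows one to choose $N$ so that
$E/N$ maps, with kernel of order prime to $p$, into an automorphism group in the
linking system of $\calf$. Smith theory, applied to a coned-off classifying space
of the kind used in \cite{PS}, then shows that the filling creates no unwanted
$p$-subgroups and no unwanted fusion.

Section \ref{s:background} contains background material, and in Section
\ref{s:two} we prove that $2$-fusion systems of torsion groups are saturated. In
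Section \ref{s:labels}, we introduce groups whose finite $p$-subgroups are
labelled by $\calf$, and study their virtually cyclic subgroups. We show in
Section \ref{s:filling} that labellings survive amalgamation and Dehn filling,
and prove the main theorems in Section \ref{s:main}. Section \ref{s:examples}
discusses the limits of these results.

\medskip

\noindent\textbf{Notation:} Maps are composed from right to left, and $c_g$ denotes
the map $x\mapsto gxg^{-1}$. In addition,
\begin{itemize}
\item $\Hom_G(P,Q)$ is the set of maps $c_g\colon P\to Q$ with $g\in G$, and
$\Aut_G(P)=N_G(P)/C_G(P)$;
\item two homomorphisms $\alpha,\beta$ with target $G$ are \emph{conjugate} if
$\beta=c_g\alpha$ for some $g\in G$;
\item $\Omega_n(A)$ is the subgroup of elements of order dividing $p^n$ in an
abelian $p$-group $A$; and
\item $A^m$ is the subgroup of $m$-th powers in an abelian group $A$.
\end{itemize}

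\section{Fusion systems and their closures}\label{s:background}

A \emph{discrete $p$-toral group} is a group $U$ with a normal subgroup
$U_0\cong(\Z/p^\infty)^r$ of finite $p$-power index. One calls $U_0$ the
\emph{identity component}, $r$ the \emph{rank}, and the pair $|U|=(r,|U/U_0|)$ the
\emph{order} of $U$. Orders are compared lexicographically, so a proper subgroup
of $U$ has smaller order than $U$. Each such group is the union of an increasing
sequence of finite subgroups.

\begin{Lem}\label{l:facts}
Let $U$ and $V$ be discrete $p$-toral groups.
\begin{enuma}
\item For each finite group $P$, there are only finitely many conjugacy classes
of injective homomorphisms $P\to V$.
\item Each proper subgroup of $U$ has index $p$ in some subgroup of $U$.
\item If each finite subgroup of $U$ embeds in $V$, then $U$ embeds in $V$.
\item A locally finite $p$-group is discrete $p$-toral if all of its elementary
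abelian subgroups are finite.
\item Let $\Gamma$ be a group. An inverse sequence of nonempty $\Gamma$-sets, each
with finitely many orbits, has nonempty limit.
\end{enuma}
\end{Lem}

\begin{proof}
For (a) and (b), see \cite[Lemmas 1.4(a) and 1.8]{BLOa}. For (c) and (e), see
\cite[Lemmas 1.5 and 1.4]{BLOc}. Point (d) is part of \cite[Proposition
1.2]{BLOd}.
\end{proof}

A \emph{fusion system} $\calf$ over a discrete $p$-toral group $S$ has as objects
the subgroups of $S$, and as morphisms certain injective homomorphisms. These
include all conjugations by elements of $S$, and each morphism is an isomorphism
in $\calf$ followed by an inclusion.

\begin{Defi}\label{d:sat}
Let $\calf$ be a fusion system over $S$, and let $P\le S$.
\begin{enuma}
\item $P$ is \emph{fully normalized} (\emph{fully centralized}) if $|N_S(P)|$
(respectively $|C_S(P)|$) is maximal in the $\calf$-isomorphism class of $P$.
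\item $P$ is \emph{fully automized} if $\Out_\calf(P)$ is finite and has
$\Out_S(P)$ as a Sylow $p$-subgroup.
\item $P$ is \emph{receptive} if each $\varphi\in\Iso_\calf(Q,P)$ extends in
$\calf$ to the group
$N_\varphi=\{x\in N_S(Q)\mid\varphi c_x\varphi^{-1}\in\Aut_S(P)\}$.
\item $P$ is \emph{centric} if $C_S(Q)\le Q$ whenever $Q$ is $\calf$-isomorphic
to $P$.
\end{enuma}
The system $\calf$ is \emph{saturated} if it satisfies the following axioms.
\begin{itemize}
\item (Sylow) Fully normalized subgroups are fully automized and fully
centralized.
\item (Extension) Fully centralized subgroups are receptive.
\item (Continuity) A homomorphism between subgroups of $S$ lies in $\calf$ if its
restrictions to all finite subgroups do.
\end{itemize}
\end{Defi}

Every subgroup of $S$ is $\calf$-isomorphic to a fully normalized one. We will
also use the following two results.

\begin{Lem}[{\cite[Lemma 1.14]{BLOc}}]\label{l:NS}
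Let $\calf$ be saturated, let $P$ be fully normalized, and let $Q$ be
$\calf$-isomorphic to $P$. Then some $\varphi\in\Hom_\calf(N_S(Q),N_S(P))$ sends
$Q$ to $P$.
\end{Lem}

\begin{Thm}[{\cite[Theorem B]{BLOd}}]\label{t:finsat}
A fusion system over a discrete $p$-toral group is saturated if it satisfies the
continuity axiom, and if the Sylow and extension axioms hold for its finite
subgroups.
\end{Thm}

\begin{Defi}\label{d:closure}
Let $U$ and $V$ be discrete $p$-toral subgroups of a group $H$.
\begin{enuma}
\item $\cHom_H(U,V)$ is the set of homomorphisms $U\to V$ whose restriction to each
finite subgroup is conjugation by an element of $H$.
\item $U\preceq_HV$ means that each finite subgroup of $U$ is $H$-conjugate to a
subgroup of $V$.
\item $V$ is \emph{finitely Sylow} in $H$ if each finite $p$-subgroup of $H$ is
conjugate to a subgroup of $V$.
\end{enuma}
For a discrete $p$-toral subgroup $S\le G$, we let $\ov\calf_S(G)$ be the fusion
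system over $S$ with morphism sets $\cHom_G(P,Q)$. It satisfies the continuity
axiom, and equals $\calf_S(G)$ if $S$ is finite.
\end{Defi}

\begin{Lem}\label{l:compact}
Let $U,V\le H$ be discrete $p$-toral.
\begin{enuma}
\item If $U\preceq_HV$, then $\cHom_H(U,V)\ne\emptyset$. The members of this set
are injective, and if one of them is surjective, then $V\preceq_HU$.
\item Among the subgroups $D\le U$ such that $D\preceq_HV$, there is one of
largest order.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a) } Write $U=\bigcup U_n$ as an increasing union of finite subgroups.
The $V$-sets $\Hom_H(U_n,V)$ are nonempty and have finitely many orbits by Lemma
\ref{l:facts}(a). Their limit $\cHom_H(U,V)$ is nonempty by Lemma
\ref{l:facts}(e). The other statements are clear.

\smallskip\noindent\textbf{(b) } Let $r$ be the largest rank of such a subgroup.
If the claim fails, there are $D_n\preceq_HV$ of rank $r$ in $U$ whose numbers of
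components tend to infinity. Set $A_n=D_n\cap U_0$. Then
$A_n\cong(\Z/p^\infty)^r\times B_n$, where the $B_n$ are finite of bounded rank
and $|B_n|\to\infty$. So the exponent of $B_n$ tends to infinity.

Each $\Omega_k(U_0)$ is finite. After passing to a subsequence, we can thus assume
that for each $k$, the group $\Omega_k(A_n)$ is equal to a fixed group $C_k$ for
all large $n$. Then $C=\bigcup C_k$ is a subgroup of $U$ with $C\preceq_HV$. It
contains a copy of $(\Z/p^k)^{r+1}$ for every $k$, and so has rank greater than
$r$. This is a contradiction.
\end{proof}

\begin{Lem}\label{l:supp}
Let $D$ be discrete $p$-toral, and let $D'$ and $D''$ be finite subgroups with
$D'D_0=D''D_0=D$. Then there is $u\in D_0$ that conjugates $D''\Omega_n(D_0)$ to
$D'\Omega_n(D_0)$ for all large $n$.
\end{Lem}

\begin{proof}
Set $p^k=|D/D_0|$, and choose $m$ such that $\Omega_m(D_0)$ contains $D'\cap D_0$
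and $D''\cap D_0$. The images of $D'$ and $D''$ in $D/\Omega_m(D_0)$ are
complements to $D_0/\Omega_m(D_0)$, and so differ by a class in
$H^1(D/D_0;D_0/\Omega_m(D_0))$. Since $D_0$ is divisible, the projection
$D_0/\Omega_m(D_0)\to D_0/\Omega_{m+k}(D_0)$ can be identified with the $p^k$-th
power map on $D_0$. It therefore kills this class. So the images of $D'$ and
$D''$ in $D/\Omega_{m+k}(D_0)$ are conjugate by an element of $D_0$.
\end{proof}

\section{Torsion groups at the prime 2}\label{s:two}

In this section $p=2$, and we prove the ``if'' part of Theorem \ref{ThC}. The
hypothesis that a group is torsion is used mainly through the next lemma.

\begin{Lem}\label{l:dihedral}
Let $A$ and $B$ be finite $2$-subgroups of a torsion group $H$, and assume that
they have a common subgroup $D$ of index $2$. Then some finite $2$-subgroup of $H$
contains $A$ and a conjugate of $B$.
\end{Lem}

\begin{proof}
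The group $\gen{A,B}/D$ is torsion and is generated by two involutions, so it is
finite. Now apply Sylow's theorem in $\gen{A,B}$.
\end{proof}

The following consequence is well known, and is usually attributed to Shunkov.

\begin{Lem}\label{l:shunkov}
A finite maximal $2$-subgroup $S$ of a torsion group $G$ is finitely Sylow.
\end{Lem}

\begin{proof}
Assume otherwise. Among the finite $2$-subgroups $Q$ that are not conjugate into
$S$, choose one for which $D=Q\cap S$ has largest order. Then $D<Q$, and $D<S$
since $S$ is maximal. Choose $A\le S$ and $B\le Q$ containing $D$ with index $2$.
Let $R$ be a finite $2$-subgroup containing $A$ and a conjugate of $B$. Since
$|R\cap S|>|D|$, the group $R$ is conjugate into $S$, and hence so is $B$. Thus
some conjugate of $Q$ meets $S$ in a subgroup of order greater than $|D|$, which is
impossible.
\end{proof}

To handle infinite $2$-subgroups, we need a variant of this argument.

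\begin{Prop}\label{p:one}
Let $H$ be a torsion group, and let $\calu$ be a finite set of discrete $2$-toral
subgroups of $H$. Assume that each finite $2$-subgroup of $H$ is conjugate to a
subgroup of some member of $\calu$. Then some member of $\calu$ is finitely Sylow
in $H$.
\end{Prop}

\begin{proof}
We write $\preceq$ for $\preceq_H$. After discarding redundant members, we can
assume that $U\not\preceq V$ for all distinct $U,V\in\calu$. We must show that
$|\calu|=1$. Assume otherwise. By Lemma \ref{l:compact}(b), we can choose distinct
$U,V\in\calu$ and a subgroup $D\le U$ with $D\preceq V$, in such a way that $|D|$
is as large as possible among all such triples. Fix $\varphi\in\cHom_H(D,V)$. Then
$D<U$ since $U\not\preceq V$, and $\varphi(D)<V$ since $V\not\preceq U$. By Lemma
\ref{l:facts}(b), there are $A\le U$ and $B\le V$ that contain $D$ and
$\varphi(D)$, respectively, with index $2$.

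Choose finite subgroups $A'\le A$ and $B'\le B$ with $A'D_0=A$ and
$B'\varphi(D_0)=B$, and set
\[ A_n=A'\,\Omega_n(D_0),\qquad B_n=B'\,\varphi(\Omega_n(D_0)),\qquad
D_n=A_n\cap D. \]
We apply Lemma \ref{l:supp} to the subgroups $A'\cap D$ and
$\varphi^{-1}(B'\cap\varphi(D))$ of $D$. After conjugating $B'$ by an element of
$\varphi(D_0)$, we get $\varphi(D_n)=B_n\cap\varphi(D)$ for all large $n$.

For such $n$, choose $h\in H$ with $c_h|_{D_n}=\varphi|_{D_n}$. Then $D_n$ has
index $2$ in both $A_n$ and $h^{-1}B_nh$. By Lemma \ref{l:dihedral}, the groups
$A_n$ and $B_n$ are conjugate into one and the same member of $\calu$. Some
$W\in\calu$ occurs for infinitely many $n$, and then $A\preceq W$ and $B\preceq W$.
Since $|A|=|B|>|D|$, the maximality of $|D|$ implies that $W=U$ and $W=V$. This
is a contradiction.
\end{proof}

\begin{Thm}\label{t:sat}
Let $G$ be a torsion group, and let $S\le G$ be a discrete $2$-toral subgroup that
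is finitely Sylow. Then $\ov\calf_S(G)$ is saturated.
\end{Thm}

\begin{proof}
By Theorem \ref{t:finsat}, it suffices to check the Sylow and extension axioms for
a finite subgroup $P\le S$. For $L\le\Aut_G(P)$, set
\[ H_L=\{x\in N_G(P)\mid c_x|_P\in L\}. \]
Choose $g_1,\dots,g_m\in G$ such that the maps $c_{g_i}|_P$ represent the
$S$-conjugacy classes in $\Hom_G(P,S)$. Let $Q\le H_L$ be a finite $2$-subgroup.
There is $x\in G$ with $xQPx^{-1}\le S$, and we can write $x=sg_ic$ with $s\in S$
and $c\in C_G(P)\le H_L$. Then $cQc^{-1}\le g_i^{-1}Sg_i$. So by Proposition
\ref{p:one}, there is $g\in G$ with $gPg^{-1}\le S$ such that
\[ U_L=H_L\cap g^{-1}Sg\quad\text{is finitely Sylow in $H_L$.} \]
Note that $U_L$ embeds in $N_S(gPg^{-1})$, and that
$U_L\cap C_G(P)\cong C_S(gPg^{-1})$.

\smallskip\noindent\textbf{Sylow axiom. } Assume $P$ is fully normalized. First take
$L=\Aut_G(P)$, so that $H_L=N_G(P)$. By Lemma \ref{l:compact}(a), there is
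$j\in\cHom_{H_L}(N_S(P),U_L)$, and it is onto since $|U_L|\le|N_S(P)|$. Hence
$N_S(P)$ is finitely Sylow in $N_G(P)$. In particular, each finite $2$-subgroup of
$C_G(P)$ embeds in $C_S(P)$. By Lemma \ref{l:facts}(c), $C_S(P')$ embeds in $C_S(P)$
for each conjugate $P'\le S$ of $P$, and so $P$ is fully centralized.

Now let $L$ be a Sylow $2$-subgroup of $\Aut_G(P)$. Since $H_L$ is torsion, each
element of $L$ is induced by an element of $2$-power order in $H_L$. It is
therefore conjugate in $L$ to an element of $\Aut_{U_L}(P)$. A proper subgroup of a
finite group cannot meet every conjugacy class, so $\Aut_{U_L}(P)=L$. Thus some
finite subgroup of $U_L$ maps onto $L$. This subgroup is conjugate in $N_G(P)$ to a
subgroup of $N_S(P)$. Hence $|\Aut_S(P)|\ge|L|$, and $P$ is fully automized.

\smallskip\noindent\textbf{Extension axiom. } Assume $P$ is fully centralized, and
take $L=\Aut_S(P)$. Thus $H_L=N_S(P)C_G(P)$. Choose $j\in\cHom_{H_L}(N_S(P),U_L)$.
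Since $C_G(P)\nsg H_L$, we have $j^{-1}(U_L\cap C_G(P))=C_S(P)$. Also, $j$ maps
$C_S(P)$ onto $U_L\cap C_G(P)$ because $P$ is fully centralized. The induced
injection from $N_S(P)/C_S(P)\cong L$ to $\Aut_{U_L}(P)\le L$ is onto as well. So
$j$ is onto, and $N_S(P)$ is finitely Sylow in $H_L$.

Let $\varphi=c_x\colon Q\to P$ be an isomorphism with $Q\le S$ and $x\in G$. Write
$N_\varphi=\bigcup R_n$ as an increasing union of finite subgroups containing $Q$.
Then $xR_nx^{-1}\le H_L$, so this group is conjugated into $N_S(P)$ by an element of
$H_L$, and hence by an element of $C_G(P)$. Thus the set of extensions of $\varphi$
in $\Hom_G(R_n,S)$ is nonempty. Two extensions that are conjugate in $S$ are
conjugate by an element of $C_S(P)$, so this set has finitely many $C_S(P)$-orbits.
By Lemma \ref{l:facts}(e), $\varphi$ extends to an element of
$\cHom_G(N_\varphi,S)$.
\end{proof}

\section{Labelled groups}\label{s:labels}

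From now until the end of the proof of Theorem \ref{t:main}, $p$ is an arbitrary
prime, and $\calf$ is a saturated fusion system over a discrete $p$-toral group
$S$. The groups that we construct along the way will not have Sylow $p$-subgroups.
Instead, each of their finite $p$-subgroups carries a label that records where in
$S$ it is to be conjugated later.

For a finite $p$-group $Q$, let $\cali(Q)$ be the set of classes $[\chi]$ of
injective homomorphisms $\chi\colon Q\to S$, where $[\chi]=[\chi']$ if
$\chi'\chi^{-1}\in\Iso_\calf(\chi(Q),\chi'(Q))$.

\begin{Defi}\label{d:label}
A \emph{labelling} of a group $G$ assigns a class $\lambda(\alpha)\in\cali(Q)$ to
each injective homomorphism $\alpha\colon Q\to G$ from a finite $p$-group, in such a
way that
\[ \lambda(c_g\alpha)=\lambda(\alpha)\qquad\text{and}\qquad
\lambda(\alpha\beta)=\lambda(\alpha)\circ\beta \]
for all $g\in G$ and all injective homomorphisms $\beta\colon Q'\to Q$. A
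homomorphism $f$ between labelled groups \emph{preserves labels} if for each such
$\alpha$, the composite $f\alpha$ is injective and has the same label as $\alpha$.
\end{Defi}

The label of a finite $p$-subgroup means the label of its inclusion. Subgroups of
$S$ are always labelled by setting $\lambda(\alpha)=[\alpha]$. If a finite subgroup
$P\le S$ is embedded in a labelled group $G$ with labels preserved, then
$\Aut_G(P)\le\Aut_\calf(P)$ by definition.

Let $f\colon G\to G'$ be a surjection of finite groups with kernel of order prime to
$p$. By Sylow's theorem, each injective homomorphism from a $p$-group to $G'$ lifts
to $G$, uniquely up to conjugacy. So a labelling of either group induces a
labelling of the other, for which $f$ preserves labels.

\begin{Lem}\label{l:model}
Let $P\le S$ be finite and fully normalized. Then there is a labelled, locally
finite group $M$ containing $N_S(P)$, such that the inclusion preserves labels,
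$P\nsg M$, and $\Aut_M(P)=\Aut_\calf(P)$.
\end{Lem}

\begin{proof}
By \cite{LL}, there is a centric linking system $\call$ associated to $\calf$. This
is a category whose objects are the centric subgroups of $S$, and in which all
endomorphisms are automorphisms. It comes with a functor $\pi\colon\call\to\calf$
that is surjective on morphism sets, and with injections
\[ \delta_{R,R'}\colon\{x\in S\mid xRx^{-1}\le R'\}\longrightarrow\Mor_\call(R,R') \]
that are compatible with composition. Write $\delta_R=\delta_{R,R}$. The following
properties hold (see \cite[Corollary A.5]{BLOb} or \cite[\S1]{Gonzalez}).
\begin{enumerate}[\rm(L1)]
\item $\pi(\delta_{R,R'}(x))=c_x$, and $\delta_R(R)$ has finite index in
$\Aut_\call(R)$.
\item $\psi\,\delta_R(x)=\delta_{R'}(\pi(\psi)(x))\,\psi$ for all
$\psi\in\Mor_\call(R,R')$ and $x\in R$.
\item Each object is isomorphic to an object $R'$ for which $\delta_{R'}(N_S(R'))$
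has finite index prime to $p$ in $\Aut_\call(R')$.
\item Let $\theta\in\Iso_\call(R',R'')$, $R'\le Q'\le N_S(R')$, and
$R''\le Q''\le N_S(R'')$. If $\theta\delta_{R'}(Q')\theta^{-1}\le\delta_{R''}(Q'')$,
then there is $\tilde\theta\in\Mor_\call(Q',Q'')$ with
$\tilde\theta\,\delta_{R',Q'}(1)=\delta_{R'',Q''}(1)\,\theta$.
\end{enumerate}

Set $R=PC_S(P)$. It is centric since $P$ is fully centralized, and $\Aut_\call(R)$
is locally finite by (L1). We first define a labelling of this group. Let
$\alpha\colon Q\to\Aut_\call(R)$ be injective, where $Q$ is a finite $p$-group. The
action of $Q$ on a finite set of order prime to $p$ has a fixed point. So by (L3),
there are $\psi'\in\Iso_\call(R,R')$ and $\chi'\colon Q\to N_S(R')$ such that
\[ \psi'\alpha(x)\psi'^{-1}=\delta_{R'}(\chi'(x))\qquad\text{for all }x\in Q. \]
Let $(\psi'',\chi'')$ be another such pair, where $\psi''$ has target $R''$. Apply
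(L4) with $\theta=\psi''\psi'^{-1}$, $Q'=\chi'(Q)R'$, and $Q''=\chi''(Q)R''$. For
$x\in Q$ and $y=\chi'(x)$, it follows from (L2) that
\begin{align*}
\delta_{R'',Q''}\bigl(\pi(\tilde\theta)(y)\bigr)\,\theta
&=\tilde\theta\,\delta_{Q'}(y)\,\delta_{R',Q'}(1)
=\tilde\theta\,\delta_{R',Q'}(1)\,\delta_{R'}(y)\\
&=\delta_{R'',Q''}(1)\,\theta\,\delta_{R'}(y)
=\delta_{R'',Q''}(\chi''(x))\,\theta.
\end{align*}
Thus $\chi''=\pi(\tilde\theta)\chi'$, and $\lambda(\alpha)=[\chi']$ is well defined.
This is clearly a labelling. On taking $\psi'$ to be the identity, we see that
$\delta_R\colon N_S(R)\to\Aut_\call(R)$ preserves labels.

Now set $M=\{\psi\in\Aut_\call(R)\mid\pi(\psi)(P)=P\}$, and identify
$N_S(P)\le N_S(R)$ with its image under $\delta_R$. By (L2), $P\nsg M$, and
$\psi\in M$ acts on $P$ as $\pi(\psi)$. Since $P$ is receptive, each element of
$\Aut_\calf(P)$ extends to a morphism in $\calf$ defined on $R$. This morphism sends
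$R$ into, and hence onto, itself, and it lifts to $M$. So
$\Aut_M(P)=\Aut_\calf(P)$.
\end{proof}

We also need some control over the torsion at primes other than $p$. Involutions
require special treatment when $p$ is odd, because filling an infinite dihedral
group enlarges their centralizers.

\begin{Defi}\label{d:adm}
A labelled group $G$ is \emph{admissible} if
\begin{enumerate}[\rm(A1)]
\item each element of prime order $q\notin\{2,p\}$ has finite centralizer in $G$;
and
\item when $p$ is odd, $\Aut_G(R)$ is a $2$-group for each finite $2$-subgroup
$R\le G$.
\end{enumerate}
\end{Defi}

\begin{Defi}\label{d:compat}
Let $E$ be an infinite virtually cyclic labelled group, and let $N\nsg E$ be
infinite cyclic. We say that $N$ is \emph{compatible} if
\begin{enumerate}[\rm(C1)]
\item $E/N$ has a labelling for which the projection $E\to E/N$ preserves labels;
and
\item when $p$ is odd, $E/N$ has a normal $2$-complement, and any two
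homomorphisms from a finite $2$-group to $E$ that agree modulo $N$ are conjugate
in $E$.
\end{enumerate}
\end{Defi}

The next proposition is the key step in the construction.

\begin{Prop}\label{p:vc}
Let $E$ be an infinite virtually cyclic subgroup of an admissible group $G$. Then
each finite subgroup of $E$ is a $\{2,p\}$-group. Furthermore, there is an infinite
cyclic subgroup $N_0\nsg E$ such that $N_0^\ell$ is compatible for every prime
$\ell\ne p$.
\end{Prop}

\begin{proof}
\textbf{Step 1: The structure of $E$. } Let $K$ be the largest finite normal
subgroup of $E$. Then $E/K$ is infinite cyclic or infinite dihedral. Accordingly,
either $E=K\rtimes\gen{x}$ with $x$ of infinite order, or $E=A*_KB$ with
$|A:K|=|B:K|=2$. Each finite subgroup of $E$ is conjugate to a subgroup of $K$ in
the first case, and of $A$ or $B$ in the second. Let $E_+\nsg E$ be the subgroup of
index at most $2$ such that $E_+/K$ is infinite cyclic.

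Since $C_E(K)$ is infinite, $K$ is a $\{2,p\}$-group by (A1). This proves the first
statement. If $p=2$, set $P=K$. If $p$ is odd, then $K$ has a normal $2$-complement
$P$ by (A2) and Frobenius's normal complement theorem. In that case $P$ is a
$p$-group, and it contains every finite $p$-subgroup of $E$. For all $p$ we have
$P\nsg E$.

Choose a representative of the label of $P$ whose image is fully normalized, and
use it to identify $P$ with a subgroup of $S$. Then $\Aut_E(P)\le\Aut_\calf(P)$.

\smallskip\noindent\textbf{Step 2: A target group. } We claim that there is a
labelled, locally finite group $M^*$ with $P\nsg M^*$ and
$\Aut_{M^*}(P)=\Aut_\calf(P)$ such that
\begin{enumi}
\item for each finite group $D$ with $K\le D\le E$, there is a label preserving
homomorphism $\rho_D\colon D\to M^*$ that is the identity on $P$; and
\item any two homomorphisms $K\to M^*$ that are the identity on $P$ are conjugate by
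an element of $C_{M^*}(P)$.
\end{enumi}
Let $M$ be as in Lemma \ref{l:model}.

Assume first that $p=2$, and set $M^*=M$. Then (ii) is trivial since $K=P$. The
group $D$ in (i) is a $2$-group. Let $\chi\colon D\to S$ represent its label, so
that $\chi|_P\in\Hom_\calf(P,S)$. By Lemma \ref{l:NS}, there is
$\varphi\in\Hom_\calf(N_S(\chi(P)),N_S(P))$ with $\varphi\chi(P)=P$. The homomorphism
$\varphi\chi\colon D\to N_S(P)\le M$ preserves labels, and restricts to an element of
$\Aut_\calf(P)=\Aut_M(P)$. We obtain $\rho_D$ by composing it with an inner
automorphism of $M$.

Now assume that $p$ is odd. Choose a finite subgroup $M_1\le M$ containing $P$ such
that $\Aut_{M_1}(P)=\Aut_\calf(P)$, and a Sylow $2$-subgroup $Y$ of $C_{M_1}(P)$. Set
$M^*=N_{M_1}(Y)/Y$, with the induced labelling. Then $P\nsg M^*$, the group
$C_{M^*}(P)$ has odd order, and $\Aut_{M^*}(P)=\Aut_\calf(P)$ by the Frattini
argument. Hence, by Sylow's theorem, each homomorphism from a finite $2$-group to
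$\Aut_\calf(P)$ lifts to $M^*$, uniquely up to conjugation by $C_{M^*}(P)$. Each group
$D$ as in (i) is a semidirect product of $P$ with a $2$-group, and (i) and (ii)
follow.

\smallskip\noindent\textbf{Step 3: A label preserving homomorphism
$\rho\colon E\to M^*$. } If $E=A*_KB$, then by (ii), we can conjugate $\rho_B$ so that
it agrees with $\rho_A$ on $K$. These two maps together define $\rho$.

If $E=K\rtimes\gen{x}$, choose $m\in M^*$ with $c_m|_P=c_x|_P$. Then
$c_m^{-1}\rho_Kc_x$ is the identity on $P$, so by (ii) it equals $c_y\rho_K$ for some
$y\in M^*$. Hence $\rho_K$ extends to a homomorphism $\rho$ with $\rho(x)=my$.

In both cases $\rho$ preserves labels, by the description of the finite subgroups of
$E$ in Step 1. Its image is finite, since $E$ is finitely generated and $M^*$ is
locally finite.

\smallskip\noindent\textbf{Step 4: The choice of $N_0$. } Set $J=\Ker(\rho)$. If
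$p=2$, then $J$ is torsion free and hence infinite cyclic, and we set $N_0=J$.

If $p$ is odd, then $J_0=J\cap K$ is a normal $2$-subgroup of $E$. Let $C$ be the
centralizer of $J_0$ in $J\cap E_+$. It is normal in $E$, and has $2$-power index in
$J$ by (A2). It is an extension of the central subgroup $Z(J_0)$ by an infinite
cyclic group, so it is abelian. Thus $N_1=C^{|J_0|}$ is infinite cyclic, normal in $E$,
and of $2$-power index in $J$. Set $N_0=N_1^2$.

Fix a prime $\ell\ne p$, and set $N=N_0^\ell$. For all $p$, the kernel $J/N$ of
$E/N\to\rho(E)$ has order prime to $p$. So $E/N$ inherits a labelling from $\rho(E)$,
and (C1) holds.

\smallskip\noindent\textbf{Step 5: Condition (C2). } Assume $p$ is odd, and let $R$ be
a Sylow $2$-subgroup of $K$. Then $E=PN_E(R)$ by the Frattini argument, so by (A2),
$E$ acts on $K/P\cong R$ through a $2$-group. The centralizer of $K/P$ in $E_+/P$ is
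therefore normal of $2$-power index in $E/P$. It is abelian, being central by cyclic.
So $E/PN$ has an abelian normal subgroup of $2$-power index, and hence has a normal
$2$-complement. Since $|P|$ is odd, $E/N$ has one as well.

Let $\sigma,\sigma'\colon Q\to E$ agree modulo $N$, where $Q$ is a finite $2$-group.
Then $u\mapsto\sigma'(u)\sigma(u)^{-1}$ is a cocycle with values in $N\le N_1^2$, for
the action of $Q$ on $N_1\cong\Z$ defined by $\sigma$. It is thus the square of a
cocycle with values in $N_1$. Since $H^1(Q;N_1)$ has order at most $2$, it is a
coboundary. So $\sigma$ and $\sigma'$ are conjugate by an element of $N_1$.
\end{proof}

\section{Amalgams and Dehn fillings}\label{s:filling}

We now restrict attention to hyperbolic groups in the sense of Gromov, and show that
admissibility is preserved by the two operations used in the construction. We need
the following standard facts about a hyperbolic group $G$.
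\begin{enumerate}[\rm(H1)]
\item Each infinite subgroup of $G$ contains an element of infinite order
\cite[Chapter 8]{GH}.
\item Each $g\in G$ of infinite order lies in a unique maximal virtually cyclic
subgroup $E(g)$. It consists of those $x$ such that $xg^nx^{-1}=g^{\pm n}$ for some
$n\ge1$ \cite[\S1]{Olsh}.
\item Amalgams and HNN extensions of hyperbolic groups over finite subgroups are
hyperbolic.
\item There is a finite dimensional $G$-CW complex $X$ with finite stabilizers such
that $X^Q$ is contractible for each finite subgroup $Q\le G$ \cite{MS}.
\end{enumerate}

The group $G$ is hyperbolic relative to $E(g)$, and $E(g)$ is hyperbolically embedded
in $G$ (see \cite[Corollary 1.7]{Osin-el} and \cite[Theorem 6.8]{DGO}). So the Dehn
filling theorems of Osin \cite[Theorem 1.1 and Corollary 1.2]{Osin} and Sun
\cite[Theorem 2.5]{Sun} specialize to the following statement.

\begin{Thm}\label{t:dehn}
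Let $G$ be hyperbolic, and let $E=E(g)$ for some $g\in G$ of infinite order. There is
a finite subset $\Phi\subseteq E\smallsetminus\{1\}$ with the following property. Let
$N\nsg E$ have finite index and be disjoint from $\Phi$, and let $\tilde N$ be its
normal closure in $G$. Then
\begin{enuma}
\item $\tilde N\cap E=N$, and $G/\tilde N$ is hyperbolic; and
\item $\tilde N$ is the free product of the groups $tNt^{-1}$, where $t$ runs over
some set of representatives for the left cosets of $E\tilde N$ in $G$.
\end{enuma}
\end{Thm}

We call $N$ \emph{deep} if it is disjoint from $\Phi$. A group is \emph{good} if it is
labelled, admissible, and hyperbolic. A homomorphism between good groups is
\emph{good} if it preserves labels and has torsion free kernel. Composites of good
homomorphisms are good.

\begin{Lem}\label{l:amalgam}
Let $G'$ be an amalgamated product of two good groups, or an HNN extension of a good
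group, along a label preserving isomorphism between finite $p$-subgroups. Then $G'$
has a labelling for which it is good, and for which the inclusions of the given groups
are good.
\end{Lem}

\begin{proof}
By (H3), $G'$ is hyperbolic. Consider its action on the Bass--Serre tree. Let
$\alpha\colon Q\to G'$ be injective, where $Q$ is a finite $p$-group. Then $\alpha(Q)$
fixes a nonempty subtree. Each fixed vertex determines a label for $\alpha$, obtained
by conjugating $\alpha$ into the corresponding vertex group. Adjacent fixed vertices
determine the same label, since the identification of edge groups preserves labels.
This defines a labelling of $G'$ that extends the given ones.

If $q\ne p$, then a nontrivial finite $q$-subgroup of $G'$ fixes no edge, and so fixes
exactly one vertex. Its normalizer therefore lies in a conjugate of a vertex group,
and (A1) and (A2) follow.
\end{proof}

For the next two results, let $G$ be hyperbolic, let $E=E(g)$, and let $N\nsg E$ be
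deep and infinite cyclic. Set $\ov G=G/\tilde N$ and $\ov E=E/N\le\ov G$, and write
$\bar x$ for the image of $x\in G$. By Theorem \ref{t:dehn}(b), $\tilde N$ is a free
group.

To a homomorphism $\alpha\colon Q\to\ov G$ from a finite group, we associate a bipartite
graph $\Lambda(\alpha)$. It has two kinds of vertices:
\begin{itemize}
\item the $\tilde N$-conjugacy classes $[\sigma]$ of homomorphisms $\sigma\colon Q\to G$
that lift $\alpha$; and
\item the cosets $\xi\in\ov G/\ov E$ that are fixed by $\alpha(Q)$.
\end{itemize}
We join $[\sigma]$ to $\xi$ if $\sigma(Q)\le xEx^{-1}$ for some $x\in G$ with
$\bar x\ov E=\xi$. This does not depend on the representative $\sigma$.

\begin{Lem}\label{l:graph}
If $Q$ has prime power order, then $\Lambda(\alpha)$ is nonempty and connected.
\end{Lem}

\begin{proof}
Let $X$ be as in (H4). Since $\tilde N$ is torsion free, it acts freely on $X$. So
$Y=X/\tilde N$ is a $\ov G$-CW complex and a classifying space for $\tilde N$.

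The group $E$ acts on $\R$ with finite stabilizers through its infinite cyclic or
dihedral quotient, and $N$ acts freely. Since the fixed sets of finite subgroups in $X$
are contractible, there is a cellular $E$-map $f\colon\R\to X$. It induces an
$\ov E$-map from the circle $C=\R/N$ to $Y$. Let $Y^+$ be the finite dimensional
$\ov G$-CW complex obtained by attaching $\ov G\times_{\ov E}\mathrm{Cone}(C)$ to $Y$
along $\ov G\times_{\ov E}C$.

Thus one disc is attached for each coset in $\ov G/\ov E\cong G/E\tilde N$. The
boundary of the disc indexed by $tE\tilde N$ represents a generator of $tNt^{-1}$ in
$H_1(Y;\Z)=\tilde N/[\tilde N,\tilde N]$. By Theorem \ref{t:dehn}(b), these classes
form a basis for $H_1(Y;\Z)$, and $H_i(Y;\Z)=0$ for $i\ge2$. So $Y^+$ is acyclic. Let
$Q$ act on it via $\alpha$, and let $q$ be a prime such that $Q$ is a $q$-group. By
Smith theory \cite[\S\,VII.10]{Brown}, the fixed set $(Y^+)^Q$ is $\F_q$-acyclic. In
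particular, it is nonempty and connected.

Let $y\in Y^Q$, and let $z\in X$ lie over $y$. The stabilizer $G_z$ maps isomorphically
onto $\ov G_y$, so $\alpha$ has a unique lift $\sigma\colon Q\to G_z$. The class
$[\sigma]$ depends only on $y$. By uniqueness of path lifting for the covering
$X\to Y$, it is constant on each component of $Y^Q$. Every class occurs, since
$X^{\sigma(Q)}\ne\emptyset$ for each lift $\sigma$. So $Y^Q$ is a disjoint union of
nonempty subcomplexes $Y_{[\sigma]}$, one for each vertex of the first kind.

The space $(Y^+)^Q$ is the union of $Y^Q$ with the fixed sets $D_\xi$ in the discs
indexed by the vertices $\xi$ of the second kind. Each $D_\xi$ contains a cone point,
and distinct $D_\xi$ can meet only inside $Y^Q$. Assume that $D_\xi$ meets
$Y_{[\sigma]}$, where $\xi=\bar x\ov E$. Then there is $r\in\R$ whose image in $C$ is
fixed by $\bar x^{-1}\alpha(Q)\bar x$, and such that $x f(r)$ lies over $Y_{[\sigma]}$.
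Since $N$ acts freely on $\R$, the homomorphism $c_{\bar x}^{-1}\alpha$ lifts to some
$\tau\colon Q\to E_r$. Then $c_x\tau$ is a lift of $\alpha$ that fixes $xf(r)$. It thus
represents $[\sigma]$, and it takes values in $xEx^{-1}$. So $[\sigma]$ is joined to
$\xi$.

Since $(Y^+)^Q$ is nonempty and connected, so is $\Lambda(\alpha)$.
\end{proof}

\begin{Prop}\label{p:fill}
Assume that $G$ is good, and that $N$ is deep and compatible. Then $\ov G$ has a
labelling for which $\ov G$ and the projection $G\to\ov G$ are good.
\end{Prop}

\begin{proof}
The group $\ov G$ is hyperbolic and $\tilde N$ is torsion free by Theorem
\ref{t:dehn}. Fix a labelling of $\ov E$ as in (C1).

\smallskip\noindent\textbf{The labelling. } Let $\alpha\colon Q\to\ov G$ be injective,
where $Q$ is a finite $p$-group. Assign to a vertex $[\sigma]$ of $\Lambda(\alpha)$ the
label of $\sigma$ in $G$. Assign to a vertex $\bar x\ov E$ the label of
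$c_{\bar x}^{-1}\alpha$ in $\ov E$. Adjacent vertices receive the same element of
$\cali(Q)$, since $E\to\ov E$ preserves labels. By Lemma \ref{l:graph}, all vertices
receive the same element, and we define $\lambda(\alpha)$ to be that element. Restricting
or conjugating $\alpha$ carries vertices to vertices, so this is a labelling. By
construction, $G\to\ov G$ preserves labels.

\smallskip\noindent\textbf{Condition (A1). } Let $Q\le\ov G$ have prime order
$q\notin\{2,p\}$, and let $\alpha$ be its inclusion. By Proposition \ref{p:vc}, $E$ has
no element of order $q$. So $\Lambda(\alpha)$ has no edges, and hence consists of a
single vertex. This vertex is fixed by $C_{\ov G}(Q)$. If it is a coset, then
$C_{\ov G}(Q)$ lies in a conjugate of the finite group $\ov E$. If it is a class
$[\sigma]$, then each element of $C_{\ov G}(Q)$ has a preimage that centralizes
$\sigma(Q)$. In that case $C_{\ov G}(Q)$ is the image of the finite group
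$C_G(\sigma(Q))$.

\smallskip\noindent\textbf{Condition (A2). } Assume $p$ is odd, and let
$\alpha\colon R\to\ov G$ be the inclusion of a finite $2$-subgroup. If $\alpha$ has no
lift, then $\Lambda(\alpha)$ consists of a single coset, and so $N_{\ov G}(R)$ lies in a
conjugate of $\ov E$. Since $\ov E$ has a normal $2$-complement, $\Aut_{\ov G}(R)$ is a
$2$-group.

Assume now that $\alpha$ has a lift $\sigma$. Two vertices of the first kind that are
joined to the same coset $\bar x\ov E$ have representatives with values in $xEx^{-1}$.
These representatives agree modulo $xNx^{-1}$, so they are conjugate by (C2). By Lemma
\ref{l:graph}, it follows that all lifts of $\alpha$ are conjugate in $G$. If
$\bar y\in N_{\ov G}(R)$ induces $\beta\in\Aut(R)$, then $c_y\sigma\beta^{-1}$ is a lift
of $\alpha$. So $\sigma\beta^{-1}$ is conjugate to $\sigma$ in $G$. Hence
$\Aut_{\ov G}(R)$ embeds in $\Aut_G(\sigma(R))$, which is a $2$-group.
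\end{proof}

\begin{Cor}\label{c:moves}
Let $G$ be a good group.
\begin{enuma}
\item If $g\in G$ has infinite order, then there is a good homomorphism $G\to G'$ under
which the image of $g$ has finite order that is not a power of $p$.
\item Let $g,h\in G$ be nonidentity elements of finite order, and let $n\ge1$. Then there
is a good homomorphism $G\to G'$ under which the image of $h$ lies in the normal closure
of the image of $g$, and where $G'$ has an element of finite order greater than $n$.
\end{enuma}
\end{Cor}

\begin{proof}
\textbf{(a) } Let $E=E(g)$, and let $N_0\nsg E$ be as in Proposition \ref{p:vc}. Some
power $g_0\ne1$ of $g$ lies in $N_0$. A nonidentity element of $N_0$ lies in $N_0^\ell$
for only finitely many primes $\ell$. So we can choose a prime $\ell\ne p$ such that
$N=N_0^\ell$ is deep and does not contain $g_0$. Apply Proposition \ref{p:fill}. The
image of $g$ lies in the finite group $E/N$, and the image of $g_0$ has order $\ell$.

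\smallskip\noindent\textbf{(b) } Let $G_1=G*\gen{x_1}*\gen{x_2}$, where $x_1$ and $x_2$
have infinite order. This group is obtained by two HNN extensions over the trivial
subgroup, so $G\to G_1$ is good by Lemma \ref{l:amalgam}. Set
\[ y=h\,x_1\,g\,x_1^{-1}\,x_2\,g\,x_2^{-1}. \]
This word is cyclically reduced. It is not a proper power, since the syllable $x_1$
occurs only once. So by the normal form theorem for free products,
$C_{G_1}(y^k)=\gen{y}$ for all $k\ge1$. In the cyclic word $y^k$ the syllable $x_1^{-1}$
is always followed by $x_2$, while in $y^{-k}$ it is always followed by $h^{-1}$. So these
two elements are not conjugate, and $E(y)=\gen{y}$ by (H2).

Choose an odd prime $\ell\ne p$, greater than $n$ and than the order of $h$, such that
$N=\gen{y^\ell}$ is deep. Then $N$ is compatible, since $\gen{y}$ is torsion free and
$\gen{y}/N$ has odd order prime to $p$. Let $G'=G_1/\tilde N$, which is good by
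Proposition \ref{p:fill}. The image of $y$ in $G'$ has order $\ell$. Modulo the normal
closure of $g$ in $G'$ we have $h=y$. The order of $h$ is prime to $\ell$, so $h$ is
trivial in that quotient.
\end{proof}

\section{Realizability by simple torsion groups}\label{s:main}

We can now prove Theorem \ref{ThB}, by applying the operations of the last section
infinitely often.

\begin{Thm}\label{t:main}
Let $\calf$ be a saturated fusion system over a discrete $p$-toral group $S$. Then there
is a countably infinite simple torsion group $G\ge S$ such that
\begin{enuma}
\item $S$ is finitely Sylow in $G$;
\item every $p$-subgroup of $G$ is isomorphic to a subgroup of $S$; and
\item $\calf=\ov\calf_S(G)$.
\end{enuma}
If $S$ is finite, then $S\in\Syl_p(G)$ and $\calf=\calf_S(G)$.
\end{Thm}

\begin{proof}
Write $S=\bigcup_{i\ge0}S_i$, where $1=S_0\le S_1\le\cdots$ are finite. We construct good
homomorphisms $G_0\to G_1\to G_2\to\cdots$, together with compatible label preserving
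inclusions $S_i\le G_i$. Let $G_0$ be cyclic of odd prime order different from $p$.

A \emph{task} for $G_i$ is one of the following:
\begin{enumerate}[\rm(1)]
\item a finite $p$-subgroup $Q\le G_i$, together with a representative $\chi\colon Q\to S$
of its label;
\item a finite subset $\Sigma\subseteq G_i$; or
\item a pair $(g,h)$ of elements of $G_i$.
\end{enumerate}
There are countably many tasks for each $G_i$, and we enumerate them as soon as $G_i$ has
been constructed. Fix in advance a sequence of pairs $(i_j,k_j)_{j\ge0}$ with $i_j\le j$,
in which every pair of natural numbers occurs infinitely often.

Given $G_j$, set $G_j'=G_j*_{S_j}S_{j+1}$. By Lemma \ref{l:amalgam}, this group is good,
and so is the inclusion of $G_j$. Consider the image in $G_j'$ of the $k_j$-th task for
$G_{i_j}$. According to its type, we define $G_j'\to G_{j+1}$ as follows.
\begin{enumerate}[\rm(1)]
\item If $\chi(Q)\le S_{j+1}$, then $\chi$ is a label preserving isomorphism between two
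finite $p$-subgroups of $G_j'$. Let $G_{j+1}$ be the HNN extension along it (Lemma
\ref{l:amalgam}).
\item If $\Sigma$ generates an infinite subgroup of $G_j'$, choose an element of infinite
order in that subgroup by (H1), and apply Corollary \ref{c:moves}(a) to it.
\item If $g$ and $h$ are nonidentity elements of finite order in $G_j'$, apply Corollary
\ref{c:moves}(b) with $n=j+1$.
\end{enumerate}
If the stated condition fails, set $G_{j+1}=G_j'$. Let $G$ be the direct limit of the
$G_j$. It is countable. All of the homomorphisms have torsion free kernel, so each finite
subgroup of each $G_j$ injects into $G$. In particular, $S\le G$. Conversely, finite
groups are finitely presented, so each finite subgroup of $G$ is the isomorphic image of a
finite subgroup of some $G_j$.

\smallskip\noindent\textbf{$G$ is an infinite simple torsion group. } The task
$\Sigma=\{g\}$ ensures that the image of each $g\in G_i$ eventually has finite order. So
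$G$ is torsion. Two nonidentity elements of $G$ are therefore the images of nonidentity
elements of finite order in some $G_i$. By the corresponding task of type (3), the second
lies in the normal closure of the first. Thus $G$ is simple. Since $G_0\ne1$, step (3) is
carried out infinitely often, and so $G$ has elements of arbitrarily large order.

\smallskip\noindent\textbf{(a) } Each finite $p$-subgroup of $G$ comes from a finite
$p$-subgroup of some $G_i$, and is conjugated into $S$ by a task of type (1).

\smallskip\noindent\textbf{(b) } Let $\Sigma\subseteq G_i$ be a finite set whose image
generates an infinite subgroup $H\le G$. Then it generates an infinite subgroup at every
stage. By step (2), $H$ contains an element whose order is not a power of $p$. Hence every
$p$-subgroup $U\le G$ is locally finite. By (a), each finite subgroup of $U$ embeds in $S$.
The elementary abelian subgroups of $S$ have bounded order, so $U$ is discrete $p$-toral by
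Lemma \ref{l:facts}(d). It embeds in $S$ by Lemma \ref{l:facts}(c).

\smallskip\noindent\textbf{(c) } Let $P\le S$ be finite. Each $\varphi\in\Hom_\calf(P,S)$
represents the label of $P$, and so lies in $\Hom_G(P,S)$ by a task of type (1).
Conversely, let $\varphi\in\Hom_G(P,S)$. For $j$ large, $P$ and $\varphi(P)$ lie in $S_j$,
and $\varphi$ is conjugation by an element of $G_j$. So $\varphi$ has the same label in
$G_j$ as the inclusion of $P$, which means that $\varphi\in\Hom_\calf(P,S)$. Thus $\calf$
and $\ov\calf_S(G)$ have the same morphisms with finite source. Both satisfy the continuity
axiom, so they are equal.

\smallskip
If $S$ is finite, then all $p$-subgroups of $G$ are finite by (b). The last statement then
follows from (a) and (c).
\end{proof}

Theorem \ref{ThC} is the combination of Theorems \ref{t:sat} and \ref{t:main}. It remains
to prove Theorem \ref{ThA} and Corollary \ref{CoD}.

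\begin{Thm}\label{t:finite}
For a fusion system $\calf$ over a finite $2$-group $S$, conditions {\rm(a)--(d)} in
Theorem \ref{ThA} are equivalent.
\end{Thm}

\begin{proof}
The implication (a)$\Rightarrow$(d) is contained in Theorem \ref{t:main}. The implication
(c)$\Rightarrow$(b) is clear, and (b)$\Rightarrow$(a) follows from Lemma \ref{l:shunkov} and
Theorem \ref{t:sat}.

Let $G$ be as in (d). For each of the finitely many morphisms in $\calf$, choose an element
of $G$ that induces it. Let $H$ be generated by $S$ and these elements, so that
$\calf_S(H)=\calf$. All $2$-subgroups of $H$ are finite, and $S$ is a maximal one. So
$S\in\Syl_2(H)$ by Lemma \ref{l:shunkov}, and (c) holds.
\end{proof}

\begin{Cor}\label{c:Z*}
Every finite $2$-group $S$ is a Sylow $2$-subgroup of an infinite simple torsion group $G$.
If $S\ne1$ is cyclic or generalized quaternion, then the product of any two involutions in
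$G$ has odd order, although $O_{2'}(G)=1$ and $Z(G)=1$.
\end{Cor}

\begin{proof}
Apply Theorem \ref{t:main} to $\calf_S(S)$. Two involutions whose product has even order
generate a group that contains $C_2\times C_2$. This is impossible when $S$ has only one
involution. Finally, $O_{2'}(G)$ and $Z(G)$ are proper normal subgroups of the simple group
$G$.
\end{proof}

\section{Examples and questions}\label{s:examples}

We first show that Theorem \ref{ThA} does not extend to odd primes.

\begin{Ex}\label{ex:odd}
Let $p$ be odd, and set $S=\gen{a}\times\gen{b}\cong C_p\times C_p$. Let $\calf$ be the
fusion system over $S$ generated by the isomorphism $\gen{a}\to\gen{b}$ that sends $a$ to
$b$. Then $\calf$ is not saturated, but $\calf=\calf_S(G)$ for a simple torsion group $G$
with $S\in\Syl_p(G)$.
\end{Ex}

\begin{proof}
We have $\Aut_\calf(P)=1$ for all $P\le S$. The generating isomorphism does not extend to
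$S$, so the extension axiom fails. However, when $p$ is odd and $S$ is finite, the proof of
Theorem \ref{t:main} uses saturation only through Lemma \ref{l:model}. For this system, the
conclusion of that lemma holds with $M=S$.
\end{proof}

The groups that realize exotic systems in Theorem \ref{ThA} cannot be locally finite, by
\cite[Theorem A]{BLOc}. They cannot be residually finite either, so the use of groups of
Burnside type is unavoidable.

\begin{Prop}\label{p:resfin}
Let $G$ be a residually finite torsion group with a finite maximal $2$-subgroup $S$. Then
$\calf_S(G)$ is not exotic.
\end{Prop}

\begin{proof}
Choose $N\nsg G$ of finite index with $N\cap S=1$. By Lemma \ref{l:shunkov}, $N$ contains no
involutions. We claim that for any torsion group $G$ and any $N\nsg G$ without involutions,
the inclusion of each finite $2$-subgroup $Q\le G/N$ lifts to $G$, uniquely up to
conjugation by $N$. Together with Lemma \ref{l:shunkov}, this shows that $S$ maps
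isomorphically onto a Sylow $2$-subgroup of $G/N$, and that
$\calf_S(G)\cong\calf_{SN/N}(G/N)$.

We prove the claim by induction on $|Q|$. Let $z$ be a central involution in $Q$. It lifts
to an involution $i\in G$. The product of two such lifts lies in $N$ and so has odd order,
and hence any two of them are conjugate by an element of $N$. It follows that $C_G(i)$ maps
onto $C_{G/N}(z)$, and that each lift of $Q$ is $N$-conjugate to one that sends $z$ to $i$.
Lifts of the latter kind correspond bijectively to lifts of $Q/\gen{z}$ to $C_G(i)/\gen{i}$.
The induction hypothesis applies to this group and the image in it of $C_N(i)$.
\end{proof}

When $G$ is a linear torsion group in characteristic different from $p$, it has Sylow
$p$-subgroups in the strict sense, and $BG^\wedge_p$ is the classifying space of its fusion
system \cite[Proposition 3.2]{BLOc}. Our construction gives the first property only when $S$
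is finite, and does not address the second.

\begin{Quest}
Let $\calf$ be a saturated fusion system over a discrete $p$-toral group $S$. Is there always
a torsion group $G$ with $S\in\Syl_p(G)$ and $\calf=\calf_S(G)$? Can $G$ be chosen so that
$BG^\wedge_p$ is the classifying space of $\calf$? When $S$ is finite, can $G$ be chosen to
have finite exponent?
\end{Quest}

\begin{thebibliography}{BLO4}

\bibitem[AC]{AC} M. Aschbacher and A. Chermak, A group-theoretic approach to a family of
2-local finite groups constructed by Levi and Oliver, Ann. of Math. 171 (2010), 881--978.

\bibitem[BLO1]{BLOa} C. Broto, R. Levi, and B. Oliver, Discrete models for the $p$-local
homotopy theory of compact Lie groups and $p$-compact groups, Geom. Topol. 11 (2007),
315--427.

\bibitem[BLO2]{BLOb} C. Broto, R. Levi, and B. Oliver, An algebraic model for finite loop
spaces, Algebr. Geom. Topol. 14 (2014), 2915--2981.

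\bibitem[BLO3]{BLOc} C. Broto, R. Levi, and B. Oliver, Realizability of fusion systems by
discrete groups, arXiv:2409.09703.

\bibitem[BLO4]{BLOd} C. Broto, R. Levi, and B. Oliver, Realizability of fusion systems by
discrete groups: II, arXiv:2505.16375.

\bibitem[Br]{Brown} K. Brown, Cohomology of groups, Springer-Verlag (1982).

\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel, and D. Osin, Hyperbolically embedded subgroups
and rotating families in groups acting on hyperbolic spaces, Mem. Amer. Math. Soc. 245
(2017), no. 1156.

\bibitem[GH]{GH} \'E. Ghys and P. de la Harpe (eds.), Sur les groupes hyperboliques
d'apr\`es Mikhael Gromov, Progr. Math. 83, Birkh\"auser (1990).

\bibitem[Go]{Gonzalez} A. Gonz\'alez, Finite approximations of $p$-local compact groups,
Geom. Topol. 20 (2016), 2923--2995.

\bibitem[GL]{GL} A. Gonz\'alez and R. Levi, Automorphisms of $p$-local compact groups,
J. Algebra 467 (2016).

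\bibitem[KM]{Kourovka} E. Khukhro and V. Mazurov (eds.), Unsolved problems in group theory:
the Kourovka Notebook, arXiv:1401.0300.

\bibitem[LS]{LS} I. Leary and R. Stancu, Realising fusion systems, Algebra Number Theory 1
(2007), 17--34.

\bibitem[LL]{LL} R. Levi and A. Libman, Existence and uniqueness of classifying spaces for
fusion systems over discrete $p$-toral groups, J. London Math. Soc. 91 (2015), 47--70.

\bibitem[LO]{LO} R. Levi and B. Oliver, Construction of 2-local finite groups of a type
studied by Solomon and Benson, Geom. Topol. 6 (2002), 917--990; correction, Geom. Topol. 9
(2005), 2395--2415.

\bibitem[MS]{MS} D. Meintrup and T. Schick, A model for the universal space for proper
actions of a hyperbolic group, New York J. Math. 8 (2002), 1--7.

\bibitem[Ol]{Olsh} A. Yu. Ol'shanskii, On residualing homomorphisms and $G$-subgroups of
hyperbolic groups, Internat. J. Algebra Comput. 3 (1993), 365--409.

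\bibitem[Os1]{Osin-el} D. Osin, Elementary subgroups of relatively hyperbolic groups and
bounded generation, Internat. J. Algebra Comput. 16 (2006), 99--118.

\bibitem[Os2]{Osin} D. Osin, Peripheral fillings of relatively hyperbolic groups, Invent.
Math. 167 (2007), 295--326.

\bibitem[PS]{PS} N. Petrosyan and B. Sun, Cohomology of group theoretic Dehn fillings II,
Adv. Math. 437 (2024).

\bibitem[Ro]{Robinson} G. Robinson, Amalgams, blocks, weights, fusion systems and finite
simple groups, J. Algebra 314 (2007), 912--923.

\bibitem[Su]{Sun} B. Sun, Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type
theorems, J. Algebra 542 (2020), 277--307.

\end{thebibliography}

\end{document}
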